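\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.5in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\CP}{\mathbb{C}\mathbb{P}}
\newcommand{\RP}{\mathbb{R}\mathbb{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{Three Clifford tori and the defect of the\\ Calabi quasi-morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compute the defect of the Calabi quasi-morphism on $\CP^n$ and the best constant in the Entov--Polterovich--Zapolsky inequality, which bounds the non-additivity of the associated quasi-state by the Poisson bracket. Both equal $\frac{n}{2n+2}$, in every dimension and over every coefficient field. Haim-Kislev, Khanevsky, Kislev and Rosen found the best constant for the 2-sphere and asked for the defect in that case; it is $\frac14$. The lower bound comes from a configuration of three Hamiltonian images of the Clifford torus. We also generalize the estimate of the same authors on the area of pseudo-holomorphic triangles, and obtain the optimal area bound for Clifford tori.
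\end{abstract}

\section{Introduction and main results}

\subsection{The quasi-state and the defect}

A symplectic quasi-state is a monotone functional on the functions on a symplectic manifold which is linear on Poisson commuting pairs. Entov and Polterovich \cite{EP2} obtained non-linear examples from their Calabi quasi-morphism \cite{EP1}. Together with Zapolsky \cite{EPZ}, they showed that the failure of linearity is controlled by the Poisson bracket, with a constant that depends on the defect of the quasi-morphism. Here we compute both the constant and the defect for projective spaces.

We begin with the setting. Let $(M^{2n},\omega)$ be closed, connected and monotone, so that $\omega=\kappa c_1\neq 0$ on $\pi_2(M)$ with $\kappa>0$. Write $\cG$ for the universal cover of its Hamiltonian group. Fix a field $\bK$, and let $e$ be the unit of a field factor of the even quantum homology of $M$ over $\bK$. The spectral invariants of $e$ give a homogeneous quasi-morphism $\mu:\cG\to\R$ and a quasi-state $\zeta:C^\infty(M)\to\R$; see Section \ref{prelim}. The \emph{defect} of $\mu$ is
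\[ D=\sup_{g,h\in\cG}|\mu(gh)-\mu(g)-\mu(h)|. \]
Let $C$ be the smallest constant such that
\begin{equation}\label{epz}
|\zeta(F+G)-\zeta(F)-\zeta(G)|^2\leq C\,\|\{F,G\}\|
\end{equation}
for all $F,G\in C^\infty(M)$, where $\|\cdot\|$ is the uniform norm. We give $\CP^n$ the Fubini--Study form for which a line has area $1$. Then $\kappa=\frac1{n+1}$ and $e=[\CP^n]$, and $\mu$ is the Calabi quasi-morphism up to sign.

It is proved in \cite{EPZ} that $C\leq 2D$, and it is noted there that $D$ is unknown even in the simplest examples. Kislev and Shelukhin \cite{KS} showed that $D\leq\frac{n}{n+1}$ on $\CP^n$, which gives $C\leq\frac{2n}{n+1}$. On $S^2=\CP^1$, where $\zeta$ is the median quasi-state, Zapolsky \cite{Zap} proved $C\leq1$. Haim-Kislev, Khanevsky, Kislev and Rosen \cite{HKKR} then found the exact value $C=\frac14$ by a two-dimensional argument. They deduced that $\frac18\leq D\leq\frac12$ on $S^2$, and asked for the value of $D$. Our main result answers this question and extends their theorem to all dimensions.

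\begin{theorem}\label{main}
For $M=\CP^n$, every $n\geq1$ and every field $\bK$,
\[ C=D=\frac{n}{2n+2}. \]
In particular, the defect of the Calabi quasi-morphism on $S^2$ is $\frac14$.
\end{theorem}

The quasi-state itself depends on $\bK$ in general \cite{KaS}. Theorem \ref{main} is a special case of the following statement.

\begin{theorem}\label{general}
For every $M$, $\bK$ and $e$ as above,
\[ C\leq D\leq\frac{n\kappa}{2}. \]
Both inequalities are equalities if $M$ is a monotone product of complex projective spaces.
\end{theorem}

The upper bounds have short proofs built on known ideas. The bound on $D$ combines Entov's spectral estimate for products of commutators \cite{Ent} with a lemma of Bavard \cite{Bav}. The bound $C\leq D$ follows the proof in \cite{EPZ}, with the product of two flows replaced by Strang's symmetric splitting \cite{Str}; integrators were first used in this subject in \cite{EPR}. The main work is the lower bound on $C$. To state it, call a submanifold of $\CP^n$ \emph{a Clifford torus} if it is Hamiltonian isotopic to $\T=\{|w_0|=\dots=|w_n|\}$.

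\begin{theorem}\label{tori}
Let $0<P<\sqrt{\frac{n}{2n+2}}$. There are Clifford tori $X,Y,Z\subset\CP^n$ and functions $F,G\in C^\infty(\CP^n)$ such that $\|\{F,G\}\|\leq1$ and
\[ F=0 \text{ near } Y,\qquad G=0 \text{ near } Z,\qquad F+G=P \text{ near } X. \]
\end{theorem}

For $n=1$ the tori are three almost orthogonal great circles, and this is essentially the sharpness example of \cite{HKKR}. In general we arrange for that configuration to appear in $n$ successive reduced spheres, in such a way that the $n$ contributions add up.

\begin{remark}
The lower bound uses no Floer theory. Its proof shows that $\frac{n}{2n+2}$ is the least possible defect of a stable homogeneous quasi-morphism on $\cG$, in the sense of \cite{EPZ}, whose quasi-state on $\CP^n$ vanishes on functions with displaceable support.
\end{remark}

\begin{remark}
We do not know whether $C=D=\frac{n\kappa}2$ for every manifold in Theorem \ref{general}.
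\end{remark}

\subsection{Bounds on holomorphic triangles}

Let $L\subset M$ be a closed connected monotone Lagrangian with minimal Maslov number at least $2$. Let $L_1,L_2,L_3$ be Hamiltonian isotopic to $L$, pairwise transverse and without a common point, and let $J$ be a compatible almost complex structure. A \emph{triangle} is a $J$-holomorphic disc of finite area with three boundary punctures, whose three boundary arcs lie on $L_1,L_2,L_3$ in either cyclic order. We do not require it to be immersed. Let $\Delta(L_1,L_2,L_3;J)$ be the infimum of the areas of triangles. Following \cite{HKKR}, put
\[ \cS(L_1,L_2)=\sup_{L_3,J}\Delta(L_1,L_2,L_3;J). \]
Write $\ell(x,g)$ for the Lagrangian spectral invariant of $x\in QH_*(L)$ and $g\in\cG$. It is shown in \cite[Theorem 1.1]{HKKR} that
\begin{equation}\label{old}
\cS(L,g(L))\leq\tfrac12\big(\ell(x,g)+\ell(x,g^{-1})\big)
\end{equation}
for every non-zero idempotent $x$. We allow two unrelated classes. For a class $z$ which is not nilpotent, put $\lambda(z)=\lim_{k\to\infty}\ell(z^k,\id)/k$.

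\begin{theorem}\label{triangles}
Suppose that $g(L)$ is transverse to $L$. If $x,y\in QH_*(L)$ and $x*y$ is not nilpotent, then
\[ \cS(L,g(L))\leq\tfrac12\big(\ell(x,g)+\ell(y,g^{-1})-\lambda(x*y)\big). \]
\end{theorem}

An idempotent has $\lambda=0$, so this contains \eqref{old}. For Clifford tori, \eqref{old} and the bound $\frac n{n+1}$ on the spectral norm \cite{KS} give $\cS\leq\frac{n}{2n+2}$. Theorem \ref{triangles} halves this, and Theorem \ref{tori} shows that the result is optimal.

\begin{theorem}\label{cliffordTriangles}
The supremum of $\cS(L_1,L_2)$ over transverse pairs of Clifford tori in $\CP^n$ equals $\frac{n}{4n+4}$.
\end{theorem}

The same upper bound was obtained for $\RP^n$ in \cite{HKKR}, where sharpness was shown for $n=1$.

\subsection{Organization of the paper}
Section \ref{prelim} collects the facts about spectral invariants that we use. Section \ref{toriSection} proves Theorem \ref{tori}. Theorems \ref{main} and \ref{general} are proved in Section \ref{defectSection}, and Theorems \ref{triangles} and \ref{cliffordTriangles} in Section \ref{triangleSection}.

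\section{Preliminaries}\label{prelim}

\subsection{Hamiltonian spectral invariants}

Let $N$ be the minimal Chern number of $M$, and let $QH_*(M)=H_*(M;\bK)\otimes\bK[q,q^{-1}]$ with $\deg q=-2N$. We write $|x|$ for the degree of a homogeneous class, so that $|x*y|=|x|+|y|-2n$. A Hamiltonian is \emph{normalized} if it has zero mean at all times, and $\phi_H\in\cG$ is the class of its flow. The following properties of the spectral invariants $c(x,g)$ are standard. See \cite{EP1} for $\bK=\C$, and \cite{LZ}, applied to the diagonal, for any field.

\begin{proposition}\label{properties}
For non-zero homogeneous classes $x,y$ of even degree and $g,h\in\cG$ the following hold.
\begin{description}
\item[Triangle inequality] $c(x*y,gh)\leq c(x,g)+c(y,h)$ if $x*y\neq0$.
\item[Invariance] $c(x,hgh^{-1})=c(x,g)$.
\item[Valuation] $c(x,\id)=-\kappa Nk$, where $q^k$ is the lowest power of $q$ in $x$. In particular $c(x,\id)\leq\frac\kappa2|x|$.
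\item[Duality] $c(x,g)=-\inf c(y,g^{-1})$, where $y$ runs over the classes of degree $2n-|x|$ for which $[pt]$ has a non-zero coefficient in $x*y$.
\end{description}
\end{proposition}

\subsection{The quasi-morphism and the quasi-state}

Our assumption on $e$ means that $e\in QH_{2n}(M)$ is a non-zero idempotent and that every non-zero homogeneous element of the ring $e*QH_{ev}(M)$ is invertible in this ring. For $e=[\CP^n]$ this holds over any field, since $QH_*(\CP^n)=\bK[u,u^{-1}]$, where $u$ is the hyperplane class. Put
\[ \mu(g)=\lim_{k\to\infty}\frac{c(e,g^k)}{k},\qquad \zeta(F)=\langle F\rangle+\mu(\phi_{F-\langle F\rangle}), \]
where $\langle F\rangle$ is the mean value of $F$. By \cite{EP1,EP3,EPZ}, $\mu$ is a homogeneous quasi-morphism, hence invariant under conjugation, and
\begin{equation}\label{stable}
|\mu(\phi_H)-\mu(\phi_K)|\leq\int_0^1\|H_t-K_t\|\,dt
\end{equation}
for normalized $H$ and $K$. The functional $\zeta$ is monotone, Hamiltonian invariant and linear on Poisson commuting pairs. It satisfies $\zeta(1)=1$ and vanishes on functions with displaceable support \cite{EP2}. We recall the following consequence, which goes back to \cite{BiEP,EP2}.

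\begin{lemma}\label{stem}
Let $M$ be a monotone product of projective spaces and let $L$ be a product of Clifford tori. If $F$ equals a constant $r$ near $L$, then $\zeta(F)=r$.
\end{lemma}

\begin{proof}
We may assume that $r=0$ and that $L$ is the central fiber of the standard moment map $\rho$. Choose a smooth function $u$ which vanishes near $\rho(L)$ and satisfies $|F|\leq u\circ\rho$. Every other fiber of $\rho$ is displaced by a permutation of the homogeneous coordinates in one of the factors. By a partition of unity, $u\circ\rho$ is a finite sum of commuting functions with displaceable supports. Hence $\zeta(\pm u\circ\rho)=0$, and monotonicity gives $\zeta(F)=0$.
\end{proof}

\subsection{Lagrangian spectral invariants}

Let $L$ be as in the introduction, with area equal to $\tau$ times the Maslov index on $\pi_2(M,L)$ and with minimal Maslov number $N_L$. If $\bK$ does not have characteristic $2$, assume that $L$ is oriented and spin. The algebra $QH_*(L)$ is taken over $\bK[q,q^{-1}]$, now with $\deg q=-N_L$. Its unit $[L]$ has degree $n$. We use the following facts from \cite{LZ}.

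\begin{proposition}\label{lagProperties}
Assume $QH_*(L)\neq0$. For non-zero $x,y\in QH_*(L)$ and $g,h\in\cG$ the following hold.
\begin{description}
\item[Triangle inequality] $\ell(x*y,gh)\leq\ell(x,g)+\ell(y,h)$ if $x*y\neq0$.
\item[Continuity] $|\ell(x,g)-\ell(x,\id)|$ is bounded by a constant depending only on $g$.
\item[Valuation] $\ell([L],\id)=0$ and $\ell(qx,g)=\ell(x,g)-\tau N_L$. If $x$ is homogeneous, then $\tau(|x|-n)\leq\ell(x,\id)\leq\tau|x|$.
\item[Duality] There is a linear functional $\epsilon_L$ on $QH_0(L)$, independent of $g$, such that $\ell([L],g)=-\inf\{\ell(y,g^{-1}):\epsilon_L(y)\neq0\}$.
\end{description}
\end{proposition}

\section{Three Clifford tori}\label{toriSection}

In this section we prove Theorem \ref{tori}. Put $\rho_k=\pi|w_k|^2$, and view $\CP^n$ as the quotient of $\{\rho_0+\dots+\rho_n=1\}\subset\C^{n+1}$ by the diagonal circle action. Fix $0<\eps<\frac18$ and set
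\[ a=\frac1{n+1},\qquad b=\frac a2+\eps a. \]
Then $\T=\{\rho_0=\dots=\rho_n=a\}$.

\subsection{Two maps of $\C^2$}

On $\C^2$, with coordinates $(w_0,w_1)$, let $\sigma=\rho_0+\rho_1$. The reduced space $S=\{\sigma=2a\}/S^1$ is a round sphere of area $2a$. On it $\rho_0\in[0,2a]$ is a height function, and the cap $\{\rho_0\leq r\}$ has area $r$. Let $E=\{\rho_0=a\}\subset S$ be the equator. Multiplication of $w_0$ by $e^{2\pi it}$ induces a rotation $R_t$ of $S$ about the poles. Fix a great circle $\gamma$ through the poles, and put
\[ \gamma'=R_{1/4-\eps}(\gamma). \]

Call a map of $\C^2$ \emph{admissible} if it is generated by a compactly supported time-dependent Hamiltonian which is invariant under the diagonal circle action. Admissible maps form a group, preserve $\sigma$, and act on $S$. Let $I$ be an open interval. A Hamiltonian on $S$ with compact support in $\{\rho_0\in I\}$ extends to an invariant Hamiltonian on $\C^2$ with compact support in $\{\rho_0\in I\}$. We use this together with a standard fact: two smoothly embedded closed discs of equal area in an open disc are related by a compactly supported Hamiltonian isotopy.

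\begin{lemma}\label{maps}
There are admissible maps $\xi$ and $\chi$ with the following properties.
\begin{enumerate}
\item[(i)] On $S$ one has $\xi(E)=\gamma'$ and $\xi\chi^{-1}(E)=\gamma$.
\item[(ii)] The map $\chi$ preserves $\{\rho_0>b\}\subset\C^2$.
\item[(iii)] If $p\in\C^2$ satisfies $\rho_0(p)=\rho_0(\xi(p))=a$ and $b<\rho_1(p)\leq1$, then $p$ and $\xi(p)$ have the same coordinate $w_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\underline{Step I:} The circle $\gamma'$ cuts the hemisphere $\{\rho_0>a\}$ of $S$ into two open discs of area $\frac a2$. The cap $\{\rho_0\geq a+b\}$ has area $a-b<\frac a2$. So there is an admissible map $\eta_+$, equal to the identity on $\{\rho_0\leq a\}\subset\C^2$, which moves this cap into one of the two discs. The curve $\eta_+^{-1}(\gamma')$ then lies in the open disc $V=\{\rho_0<a+b\}\subset S$. Like $E$, it bounds a disc of area $a$ in $V$. Choose a Hamiltonian $Q_t$ with compact support in $V$ whose time-one map takes $E$ to $\eta_+^{-1}(\gamma')$.

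We extend $Q_t$ to $\C^2$ in a particular way. The coordinate $w_0\bar w_1/|w_1|$ identifies $V$ with a round disc in $\C$, so we may regard $Q_t$ as a function on $\C$. Choose $r<a+b$ such that all $Q_t$ are supported in the centered disc of area $r$. Let $\theta$ be a smooth function with compact support in $(r,\infty)$ which equals $1$ on $[a+b,2]$. The invariant Hamiltonian
\[ \theta(\sigma)\,Q_t\big(w_0\bar w_1/|w_1|\big) \]
vanishes near $\{w_1=0\}$, and so it is smooth. Its time-one map $\xi_0$ is admissible and takes $E$ to $\eta_+^{-1}(\gamma')$. On the invariant set $\{a+b<\sigma<2,\ w_1\neq0\}$ use the Darboux coordinates $(w_0,\rho_1,\frac1{2\pi}\arg w_1)$. There the Hamiltonian does not depend on $\rho_1$, so its flow preserves $\arg w_1$. It also preserves $\sigma$. Hence $\xi_0$ has property (iii).

\medskip
\underline{Step II:} The map $\eta_+\xi_0$ takes the hemisphere $\{\rho_0<a\}$ of $S$ to a hemisphere bounded by $\gamma'$. The circle $\gamma$ cuts the latter into two open lunes, the larger of which has area $\frac a2+2\eps a>b$. So there is an admissible map $\eta_-$, equal to the identity on $\{\rho_0\geq a\}\subset\C^2$, such that
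\[ \xi=\eta_+\xi_0\eta_- \]
moves the cap $\{\rho_0\leq b\}$ into this lune. Both $\eta_+$ and $\eta_-$ fix the hypersurface $\{\rho_0=a\}\subset\C^2$ pointwise. Therefore $\xi(E)=\gamma'$, and $\xi$ inherits (iii) from $\xi_0$.

\medskip
\underline{Step III:} By Step II the curve $\xi^{-1}(\gamma)$ lies in the open disc $\{\rho_0>b\}\subset S$. Like $E$, it bounds a disc of area $a$ there. Choose an admissible map $\chi$, equal to the identity on $\{\rho_0\leq b\}\subset\C^2$, which takes $\xi^{-1}(\gamma)$ to $E$. Then (i) and (ii) hold.
\end{proof}

\subsection{The tori}

Put $\psi=\chi\xi^{-1}$. For $0\leq k\leq n-1$, let $\psi_k$ and $\chi_k$ be the maps of $\C^{n+1}$ which apply $\psi$ and $\chi$ to the pair
\[ p_k(w)=(w_k,w_{k+1}) \]
and fix the other coordinates. They induce Hamiltonian diffeomorphisms of $\CP^n$. Define
\[ \Psi=\psi_0\circ\dots\circ\psi_{n-1},\qquad \Theta=\chi_0\circ\dots\circ\chi_{n-1}, \]
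and consider the Clifford tori
\[ X=\T,\qquad Y=\Psi^{-1}(\T),\qquad Z=\Psi^{-1}\Theta(\T). \]
The next lemma says that in each of $n$ stages, a rotation needs almost a quarter turn to pass from $Y$ to $Z$.

\begin{lemma}\label{quarter}
Let $0\leq j\leq n-1$. Let $y\in Y$ satisfy $\rho_k(y)=a$ for all $k<j$, and $0<\rho_j(y)<2a$. Suppose that multiplying the coordinates $w_0,\dots,w_j$ of $y$ by $e^{2\pi it_0},\dots,e^{2\pi it_j}$ gives a point $z\in Z$. Then $|t_j|\geq\frac14-\eps$.
\end{lemma}

\begin{proof}
We work in $\C^{n+1}$ and denote the preimages of the tori by the same letters. They are invariant under the diagonal action, so we may choose lifts $y,z$ related by the given rotation. Let $x=\Theta^{-1}\Psi(z)\in\T$. For $0\leq k\leq n$ put
\[ y^k=\psi_k\cdots\psi_{n-1}(y),\qquad z^k=\psi_k\cdots\psi_{n-1}(z),\qquad x^k=\chi_k\cdots\chi_{n-1}(x), \]
where the products are empty for $k=n$. Then $y^0\in\T$ and $z^0=x^0$. The coordinates $w_0,\dots,w_{k-1}$ of $y^k,z^k,x^k$ are those of $y,z,x$ respectively.

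\medskip
\underline{Step I:} We claim that $y^k\in\T$ for $k\leq j$. Assume this for some $k<j$. The point $y^{k+1}=\psi_k^{-1}(y^k)$ differs from $y^k$ only in the pair $p_k$, and it has $\rho_k+\rho_{k+1}=2a$. Since $\rho_k(y^{k+1})=\rho_k(y)=a$, we get $y^{k+1}\in\T$, which proves the claim.

It follows that $p_j(y^{j+1})=\psi^{-1}(p_j(y^j))$ lies in $\{\sigma=2a\}$ and represents a point of $\psi^{-1}(E)=\gamma$. This point is not a pole, because its height is $\rho_j(y)$.

\medskip
\underline{Step II:} We claim that for $k\leq j$ the points $z^k$ and $x^k$ have the same coordinates $w_k,\dots,w_n$. This holds for $k=0$. Whenever it holds for $k$, we have $\psi(p_k(z^{k+1}))=\chi(p_k(x^{k+1}))$, that is,
\begin{equation}\label{transfer}
p_k(z^{k+1})=\xi\big(p_k(x^{k+1})\big).
\end{equation}
Suppose that $k<j$. Then $\rho_k(x^{k+1})=\rho_k(x)=a$ and $\rho_k(z^{k+1})=\rho_k(z)=a$. Moreover $x^{k+1}=\chi_{k+1}(x^{k+2})$ and $\rho_{k+1}(x^{k+2})=a>b$, so Lemma \ref{maps}(ii) gives $b<\rho_{k+1}(x^{k+1})\leq1$. By Lemma \ref{maps}(iii), $z^{k+1}$ and $x^{k+1}$ have the same coordinate $w_{k+1}$. Their later coordinates are those of $z^k$ and $x^k$, so they agree as well. This proves the claim, and therefore \eqref{transfer} holds for $k=j$.

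\medskip
\underline{Step III:} The maps $\psi_{j+1},\dots,\psi_{n-1}$ do not involve $w_0,\dots,w_j$. Hence $p_j(z^{j+1})$ is obtained from $p_j(y^{j+1})$ by multiplying the first entry by $e^{2\pi it_j}$. In particular it lies in $\{\sigma=2a\}$. By \eqref{transfer} with $k=j$, and since $\rho_j(x^{j+1})=a$, it represents a point of $\xi(E)=\gamma'$. Thus $R_{t_j}$ takes a point of $\gamma$ other than a pole to $\gamma'$. This forces $t_j\in\frac14-\eps+\frac12\Z$, and the lemma follows.
\end{proof}

\subsection{The functions}

We now combine the $n$ stages into a single Hamiltonian. Put
\[ T=\tfrac14-2\eps,\qquad d=(1-2\eps)a,\qquad d'=(1-\eps)a, \]
and consider the commuting functions $v_k=\rho_k-a$ on $\CP^n$, for $0\leq k\leq n-1$.

\begin{lemma}\label{chords}
There is a smooth function $H\geq0$ on $\CP^n$ which equals $nd$ near $X$, is supported in $K_0=\{|v_0|\leq d'\}$, and has a flow $\phi^s$ that preserves $K_0$ and satisfies
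\[ \phi^s(Y\cap K_0)\cap Z=\emptyset\qquad\text{for } |s|\leq T. \]
\end{lemma}

\begin{proof}
For $0<\delta<d'$ and $0\leq j\leq n-1$ consider the closed sets
\[ K_j=\{|v_k|\leq\delta\text{ for all }k<j,\ |v_j|\leq d'\}\subset K_0. \]
If $\delta$ is small enough, the following holds for every $j$:
\begin{itemize}
\item[$(*)$] no rotation of $w_0,\dots,w_j$ as in Lemma \ref{quarter}, with $|t_j|\leq T$, takes a point of $Y\cap K_j$ to $Z$.
\end{itemize}
Indeed, otherwise we could let $\delta\to0$ and pass to a limit of the points and of the rotations, contradicting Lemma \ref{quarter}. Fix such a $\delta$.

Choose a smooth function $\alpha:\R\to[0,d]$ which equals $d$ near $0$, is supported in $[-d',d']$, and satisfies $|\alpha'|\leq1$. Choose a smooth function $\beta:\R\to[0,1]$ which equals $1$ near $0$ and is supported in $[-\delta,\delta]$. Define
\[ H=\sum_{j=0}^{n-1}\beta(v_0)\cdots\beta(v_{j-1})\,\alpha(v_j). \]
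The summand with index $j$ is supported in $K_j$ and equals $d$ near $X$. The flow of $H$ preserves all $v_k$. In time $s$ it rotates $w_k$ by the angle $2\pi s\,\partial H/\partial v_k$, up to a sign fixed by conventions.

Let $y\in Y\cap K_0$, and let $j$ be the largest index with $y\in K_j$. The summands with larger index vanish near $y$. Hence at $y$ we have $\partial H/\partial v_k=0$ for $k>j$, and $|\partial H/\partial v_j|\leq1$. By $(*)$, $\phi^s(y)\notin Z$ for $|s|\leq T$.
\end{proof}

The last step turns the absence of short chords into a bound on a Poisson bracket. This is done by averaging along the flow, an idea used in \cite{BEP}.

\begin{proof}[Proof of Theorem \ref{tori}]
By Lemma \ref{chords} the compact sets
\[ \bigcup_{|s|\leq T/2}\phi^s(Y\cap K_0)\qquad\text{and}\qquad\bigcup_{|s|\leq T/2}\phi^s(Z\cap K_0) \]
are disjoint. Choose a smooth function $f_0:\CP^n\to[0,1]$ which equals $0$ near the first set and $1$ near the second, and put
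\[ f=\frac1T\int_{-T/2}^{T/2}f_0\circ\phi^s\,ds. \]
Then $f=0$ near $Y\cap K_0$ and $f=1$ near $Z\cap K_0$. Also
\[ |\{f,H\}|=\frac1T\big|f_0\circ\phi^{T/2}-f_0\circ\phi^{-T/2}\big|\leq\frac1T. \]
The function $u(r)=\sqrt{2Tr+\eps^2}-\eps$ is smooth for $r\geq0$, with $u(0)=0$ and $0\leq uu'\leq T$. Define
\[ F=f\cdot u(H),\qquad G=(1-f)\cdot u(H). \]
Both functions vanish outside $K_0$, so $F=0$ near $Y$ and $G=0$ near $Z$. Near $X$ we have $F+G=u(nd)$. Moreover
\[ |\{F,G\}|=|\{F,u(H)\}|=u(H)u'(H)\,|\{f,H\}|\leq1. \]
As $\eps\to0$, the number $u(nd)$ tends to $\sqrt{na/2}=\sqrt{n/(2n+2)}$. Choose $\eps$ with $u(nd)\geq P$, and multiply $F$ and $G$ by $P/u(nd)$.
\end{proof}

\section{The defect and the Poisson bracket}\label{defectSection}

In this section we prove Theorem \ref{general}. Theorem \ref{main} is the case of a single factor, with $\kappa=\frac1{n+1}$.

\subsection{Bound on the defect}

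The following estimate is a version of Entov's \cite{Ent}, who worked with the quantum Euler class and rational coefficients. The proof below uses a single pair of dual classes, so it works in every characteristic.

\begin{lemma}\label{commutators}
If $w\in\cG$ is a product of $k\geq1$ commutators, then $c(e,w)\leq(k+1)n\kappa$.
\end{lemma}

\begin{proof}
Write $w=[g_1,h_1]\cdots[g_k,h_k]$, where $[g,h]=ghg^{-1}h^{-1}$, and let $\eps>0$. By duality there are classes $y_i$ of degree $0$ with $e*y_i\neq0$ and $c(e,g_i)+c(y_i,g_i^{-1})\leq\eps$. The triangle inequality and invariance give
\[ c(e*y_i,[g_i,h_i])\leq c(e,g_i)+c(y_i,h_ig_i^{-1}h_i^{-1})\leq\eps. \]
Each $e*y_i$ is invertible in $e*QH_{ev}(M)$. So is their product $x$, which has degree $2n-2nk$ and satisfies $c(x,w)\leq k\eps$. Its inverse $x'$ has degree $2n+2nk$. Hence
\[ c(e,w)\leq c(x,w)+c(x',\id)\leq k\eps+(k+1)n\kappa, \]
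and we let $\eps\to0$.
\end{proof}

\begin{proposition}\label{defectBound}
$D\leq\frac{n\kappa}2$.
\end{proposition}

\begin{proof}
We follow Bavard's argument \cite{Bav}; see also \cite{Cal}. Let $g,h\in\cG$ and $m=2k+1\geq3$. Map the fundamental group of a pair of pants to $\cG$ so that its oriented boundary circles go to $g$, $h$ and $(gh)^{-1}$. Consider the cyclic $m$-fold cover determined by sending the first two circles to $1\in\Z/m$. Since $m$ is odd, the cover has three boundary circles. Its Euler characteristic is $-m$, so its genus is $k$. The relation in its fundamental group expresses a conjugate of $(gh)^m$ as a product of $k$ commutators, a conjugate of $g^m$, and a conjugate of $h^m$. By Proposition \ref{properties} and Lemma \ref{commutators},
\[ c(e,(gh)^m)\leq(k+1)n\kappa+c(e,g^m)+c(e,h^m). \]
Dividing by $m$ and letting $k\to\infty$ gives $\mu(gh)-\mu(g)-\mu(h)\leq\frac{n\kappa}2$. The same inequality for $h^{-1}$ and $g^{-1}$ bounds this difference from below by $-\frac{n\kappa}2$.
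\end{proof}

\subsection{Bound on the quasi-state}

\begin{proposition}\label{strang}
$C\leq D$.
\end{proposition}

\begin{proof}
We may assume that $F$ and $G$ have zero mean. Let $f_s,g_s\in\cG$ be their flows, and put
\[ B=\|\{F,G\}\|,\qquad \Pi=|\zeta(F+G)-\zeta(F)-\zeta(G)|. \]
The paths $g_sf_s$ and $f_sg_s$ are generated by $G+F\circ g_s^{-1}$ and $F+G\circ f_s^{-1}$. For $s\geq0$, each of these normalized Hamiltonians is within $sB$ of $F+G$ in the uniform norm. Fix $r>0$, and run the first Hamiltonian for time $r$ and then the second one for time $r$. The resulting path represents $f_rg_{2r}f_r$. We compare it with the flow of $F+G$ for time $2r$. After a common reparametrization of time, \eqref{stable} gives
\[ |\mu(f_rg_{2r}f_r)-2r\zeta(F+G)|\leq2\int_0^rsB\,ds=r^2B. \]
On the other hand $f_rg_{2r}f_r$ is conjugate to $f_{2r}g_{2r}$, and so
\[ |\mu(f_rg_{2r}f_r)-2r\zeta(F)-2r\zeta(G)|\leq D. \]
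Thus $2r\Pi\leq D+r^2B$ for every $r>0$, which implies $\Pi^2\leq DB$.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{general}]
The two inequalities are Propositions \ref{defectBound} and \ref{strang}. Now let $M=\prod_i\CP^{n_i}$ be monotone, so that $n=\sum n_i$ and a line in the $i$-th factor has area $\kappa(n_i+1)$. Let $0<P_i<\sqrt{\kappa n_i/2}$. After rescaling, Theorem \ref{tori} gives Clifford tori $X_i,Y_i,Z_i$ and functions $F_i,G_i$ on the $i$-th factor, with constant $P_i$ and with $\|\{F_i,G_i\}\|\leq1$. Put
\[ F=\sum_iP_iF_i,\qquad G=\sum_iP_iG_i. \]
Then $\|\{F,G\}\|\leq\sum P_i^2$. Applying Lemma \ref{stem} to $\prod Y_i$, $\prod Z_i$ and $\prod X_i$ gives
\[ \zeta(F)=\zeta(G)=0,\qquad \zeta(F+G)=\sum_iP_i^2. \]
By \eqref{epz}, $C\geq\sum P_i^2$. The right-hand side can be made arbitrarily close to $\frac{n\kappa}2$, so $C=D=\frac{n\kappa}2$.
\end{proof}

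\section{Pseudo-holomorphic triangles}\label{triangleSection}

\subsection{Bounds on the area}

We use the following sharpening of the triangle inequality. It is the content of \cite[Lemma 3.2]{HKKR}, and we recall the argument.

\begin{lemma}\label{gap}
Let $g_1,g_2,g_3\in\cG$. Suppose that the Lagrangians $L_i=g_i(L)$ are pairwise transverse and have no common point, and put $\Delta=\Delta(L_1,L_2,L_3;J)$. If $\{i,j,k\}=\{1,2,3\}$ and $x*y\neq0$, then
\[ \ell(x*y,g_i^{-1}g_k)\leq\ell(x,g_i^{-1}g_j)+\ell(y,g_j^{-1}g_k)-\Delta. \]
\end{lemma}

\begin{proof}
The filtered Floer complex of $L$ and $g_i^{-1}g_j$ is identified with that of the pair $L_i,L_j$; see \cite[Section 2.1]{HKKR}. Under these identifications the product counts triangles. The area of a triangle is the sum of the actions of its inputs minus the action of its output. Multiply two cycles which realize the spectral invariants of $x$ and $y$. The product represents $x*y$, so it contains a generator of action at least $\ell(x*y,g_i^{-1}g_k)$. This gives a triangle of area at most
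\[ \ell(x,g_i^{-1}g_j)+\ell(y,g_j^{-1}g_k)-\ell(x*y,g_i^{-1}g_k). \]
If $J$ is not regular, apply this to regular domain-dependent structures converging to $J$. By Gromov compactness, the principal component of a limit is a $J$-holomorphic triangle with the same area bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triangles}]
Fix $L_3=h(L)$ and $J$, and take $(g_1,g_2,g_3)=(\id,g,h)$. Put $z=x*y$ and $z^0=[L]$. None of the classes $z^k$ and $y*z^k$ vanishes. Lemma \ref{gap}, used with both cyclic orders, gives
\begin{align*}
\ell(y*z^k,g^{-1}h)&\leq\ell(y,g^{-1})+\ell(z^k,h)-\Delta,\\
\ell(z^{k+1},h)&\leq\ell(x,g)+\ell(y*z^k,g^{-1}h)-\Delta.
\end{align*}
Adding these inequalities and iterating, we obtain
\[ \ell(z^k,h)\leq\ell([L],h)+k\big(\ell(x,g)+\ell(y,g^{-1})-2\Delta\big). \]
By continuity, $\ell(z^k,h)/k$ tends to $\lambda(z)$. Hence $2\Delta\leq\ell(x,g)+\ell(y,g^{-1})-\lambda(z)$ for all $L_3$ and $J$.
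\end{proof}

Now let $L=\T\subset\CP^n$ with its standard spin structure, and let $\bK=\C$. Here $N_L=2$ and $\tau=\frac1{2n+2}$. By a theorem of Cho \cite[Theorem 5.6]{Cho}, see also \cite{BC}, $QH_*(\T)$ is the Clifford algebra generated by $H_{n-1}(\T;\C)$. Its bilinear form is a non-zero multiple of $q(1+\delta_{ij})$, and so it is non-degenerate. We may therefore choose anticommuting generators $x_1,\dots,x_n$ with $x_i*x_i=q[\T]$. They are represented by classical cycles, so $\ell(x_i,\id)\leq0$.

\begin{lemma}\label{clifford}
If $y\in QH_0(\T)$ and $\epsilon_L(y)\neq0$, then $y$ is not nilpotent.
\end{lemma}

\begin{proof}
For $I\subset\{1,\dots,n\}$ let $x_I$ be the ordered product of the $x_i$ with $i\in I$. A basis of $QH_0(\T)$ is given by the classes $q^{(n-|I|)/2}x_I$ with $n-|I|$ even. All of them except $\Gamma=x_1*\dots*x_n$ have $\ell(\cdot,\id)<0$. By duality with $g=\id$, they lie in the kernel of $\epsilon_L$. So $\Gamma$ has a non-zero coefficient in $y$.

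Set $q=1$. The element $\Gamma$ is invertible. It commutes with $y$, because $\Gamma x_I=(-1)^{(n-1)|I|}x_I\Gamma$ and $|I|\equiv n$ modulo $2$. Left multiplication by $x_I$ on the Clifford algebra has trace zero for $I\neq\emptyset$. Hence left multiplication by $\Gamma^{-1}y$ has trace $2^n$ times the coefficient of $\Gamma$ in $y$. This is not zero, so neither $\Gamma^{-1}y$ nor $y$ is nilpotent.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{cliffordTriangles}]
We may assume that $L_1=\T$ and $L_2=g(\T)$. Let $\eps>0$. By duality there is $y\in QH_0(\T)$ with $\epsilon_L(y)\neq0$ and $\ell([\T],g)+\ell(y,g^{-1})\leq\eps$. By Lemma \ref{clifford}, $y$ is not nilpotent. Since $y^k$ has degree $n-kn$, the valuation property gives $\lambda(y)=-n\tau$. Theorem \ref{triangles} with $x=[\T]$ now yields
\[ \cS(L_1,L_2)\leq\frac{\eps+n\tau}2=\frac\eps2+\frac{n}{4n+4}. \qedhere \]
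\end{proof}

\subsection{Sharpness}

\begin{lemma}\label{chooseJ}
Suppose that $\|\{F,G\}\|\leq1$ and $\eps>0$. There is a compatible almost complex structure $J$ such that for all tangent vectors $v$,
\[ |dF\wedge dG(v,Jv)|\leq(1+\eps)\,\omega(v,Jv). \]
\end{lemma}

\begin{proof}
Fix a Riemannian metric $m_0$. For $s>0$ let $m_s=m_0+s(dF\otimes dF+dG\otimes dG)$, with norm $|\cdot|_s$. Define $A$ by $\omega(v,w)=m_s(Av,w)$. Polar decomposition gives the compatible structure $J=A|A|^{-1}$, whose metric satisfies
\[ |v|_J^2=\omega(v,Jv)=m_s(|A|v,v)\leq|Av|_s\,|v|_s. \]
For the Hamiltonian vector field $X_F$ we have
\[ |AX_F|_s=|dF|_s\leq s^{-1/2},\qquad |X_F|_s^2=|X_F|_0^2+s\{F,G\}^2. \]
Hence $|dF|_J^4=|X_F|_J^4\leq1+|X_F|_0^2/s$, and the same holds for $G$. Since $|dF\wedge dG(v,Jv)|\leq|dF|_J|dG|_J|v|_J^2$, it suffices to take $s$ large.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{cliffordTriangles}]
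Take $P,X,Y,Z,F,G$ as in Theorem \ref{tori}, and $J$ as in Lemma \ref{chooseJ}. Small Hamiltonian perturbations make the tori pairwise transverse, while keeping $F=0$ on $Y$, $G=0$ on $Z$ and $F+G=P$ on $X$. In particular the tori have no common point.

Let $u$ be a $J$-holomorphic triangle with sides on $X,Y,Z$. The map $(F,G)\circ u$ sends its sides into the three lines that bound the planar triangle with vertices $(0,0)$, $(P,0)$, $(0,P)$, and sends its corners to these vertices. By Stokes' theorem,
\[ \frac{P^2}2=\Big|\int u^*(dF\wedge dG)\Big|\leq(1+\eps)\int u^*\omega. \]
Thus $\cS(X,Y)\geq\frac{P^2}{2(1+\eps)}$, which can be made arbitrarily close to $\frac{n}{4n+4}$.
\end{proof}

\begin{remark}
The last estimate holds for every triangle. It persists, with a slightly larger $\eps$, under small perturbations of $J$. So the lower bound is unaffected if one admits only immersed triangles or only generic $J$.
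\end{remark}

\end{document}
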